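\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dee}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Global Existence and Blow-Up for the NV Equation]{Global Existence and Blow-Up for the Zero-Energy Novikov-Veselov Equation}
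\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit formula for the solution of the zero-energy Novikov-Veselov equation with arbitrary real initial data $q_0\in H^s(\R^2)$, $s>-1$. It involves a Fredholm Pfaffian built from $q_0$ and Airy functions, and the solution exists exactly until this Pfaffian first vanishes. We deduce that the solution is global whenever $-\dee\dbar+q_0$ is nonnegative. Music and Perry, and later Nachman, Perry and Tataru, proved this under decay or integrability assumptions, which we remove. We also prove a converse. An open dense set of the remaining, supercritical, data blow up in finite time in both time directions. Near a critical potential, and in particular near zero, all supercritical data do so.
\end{abstract}
\maketitle

\section{Introduction}

The Novikov-Veselov (NV) equation at zero energy is
\begin{equation}\label{NV}
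q_t=\dee^3q+\dbar^3q-3\dee(uq)-3\dbar(\bar uq),\qquad \dbar u=\dee q,
\end{equation}
where $q$ is a real function of $z\in\C$ and $t\in\R$, and $\dee,\dbar$ are the Wirtinger derivatives. It is a completely integrable extension of the KdV equation to two dimensions, associated with the operator $L=-\dee\dbar+q$; see \cite{CMMPSS} for a survey. The direction of time is immaterial, because $q(-z,-t)$ is a solution whenever $q(z,t)$ is.

Scaling makes $H^{-1}$ the critical Sobolev space. Local well-posedness in $H^s$ was proved by Adams and Gr\"unrock \cite{AG} for $s>-3/4$, and by Chapouto, Correia and Ramos \cite{CCR} for all $s>-1$. We write $(T_-,T_+)$ for the maximal interval of existence. The conserved quantities are not coercive, and global existence is expected to depend on the spectrum of $L$.

\begin{definition}
A real potential $q\in H^s$, $s>-1$, is \emph{of nonnegative type} if $\int|\dee\varphi|^2+q\varphi^2\ge0$ for all real $\varphi\in C_c^\infty$. Otherwise it is \emph{supercritical}.
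\end{definition}

Following Murata \cite{Murata}, a locally $L^p$ potential of nonnegative type is called \emph{subcritical} if $L$ has a positive Green's function, and \emph{critical} if not. It was conjectured in \cite{CMMPSS} that critical and subcritical data give global solutions, while supercritical data may blow up. Perry \cite{Perry} treated a class of critical data. Music and Perry \cite[Theorem 1.2]{MP} constructed global classical solutions for all critical and subcritical data in the weighted space $W^{5,p}_\rho$, where $1<p<2$ and $\rho>1$. The strongest global result is due to Nachman, Perry and Tataru \cite{NPT}, who proved global well-posedness for data of nonnegative type in $\dot H^{-1}+L^1$.

For supercritical data the scattering transform can be singular along curves \cite{GN,LV,MPS}, and the arguments of these global results do not apply. To our knowledge, blow-up has been proved only for explicit solutions \cite{KM,TT}, although it is also seen numerically \cite{KK}.

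We will solve \eqref{NV} without using the scattering transform. In Section \ref{sec:green} we write down a real $2\times2$ matrix fundamental solution $\G(z,w)$ of $\dee\dbar$. It is made of Airy functions and does not depend on the data. The regularized determinant $\det_2(1-\G Q)$ has a canonical real square root $\Pf(Q)$. Given $q_0$, we set
\begin{equation}\label{P}
P(x,t)=\Pf(Q_{x,t}),\qquad Q_{x,t}(z)=\delta^2q_0(x+\delta z),\qquad\delta=(3t)^{1/3}\in\R.
\end{equation}
Let $S(t)=\exp t(\dee^3+\dbar^3)$ be the linear flow.

\begin{theorem}\label{thm:formula}
Let $q_0\in H^s$ be real, with $s>-1$. Then $(T_-,T_+)$ is the largest open interval $J\ni0$ such that $P>0$ on $\C\times J$, and on this interval
\begin{equation}\label{formula}
q(\cdot,t)=S(t)q_0-2\,\dee\dbar\log P(\cdot,t).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:global}
If $q_0\in H^s$, $s>-1$, is of nonnegative type, then the solution is global and belongs to $C(\R;H^s)$.
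\end{theorem}

Since $W^{5,p}_\rho\subset H^s$ for some $s>4$, this gives a global classical solution for the data of \cite{MP}. It also covers data such as $(1+|z|^2)^{-3/4}$, which lie outside $\dot H^{-1}+L^1$.

The converse uses the Fredholm determinant $D(k)$ of Faddeev's scattering problem for $q_0$ (Section \ref{sec:faddeev}). This is a real function whose zeros are the exceptional points. We say that $q_0$ \emph{blows up} if $T_-$ and $T_+$ are both finite.

\begin{theorem}\label{thm:blowup}
Let $\rho>1$.
\begin{itemize}
\item[(i)] If $q_0\in L^2_\rho$ and $D(k)<0$ for some $k\ne0$, then $q_0$ blows up.
\item[(ii)] Let $X$ be a topological vector space of real distributions which embeds continuously in some $H^s$, $s>-1$, and in which $C_c^\infty$ is dense. Then the set of supercritical potentials in $X$ has an open dense subset whose elements blow up.
\item[(iii)] Every critical potential in $L^2_\rho$ has a neighborhood in $L^2_\rho$ in which all supercritical potentials blow up.
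\end{itemize}
\end{theorem}

In (ii) one may take $X=H^s$, $W^{5,p}_\rho$ or the Schwartz space $\calS$. In $H^s$ the supercritical potentials are dense, as one sees by adding a wide shallow well. Hence \emph{an open dense set of $H^s$ data blow up}. By (iii), a small potential in $L^2_\rho$ gives a global solution if and only if it is of nonnegative type. For example, if $0\neq\varphi\in C_c^\infty$ and $\int\varphi\le0$, then $\eps\varphi$ is supercritical \cite{Simon76}, so it blows up for all small $\eps>0$.

Part (ii) cannot be extended to all supercritical data. The well-known lump $q=-2(1+|z|^2)^{-2}$, with $u=2\bar z^2(1+|z|^2)^{-2}$, is a supercritical static solution. It lies in every $H^s$, and in $W^{5,p}_\rho$ for $\rho\le2$.

The core of the paper is a conservation law for the resolvent of $\G Q$ (Lemma \ref{lem:conserved}), which yields \eqref{formula}. Global existence follows because a zero of $P$ would create negative spectrum. Blow-up follows from the limit $P(3k^2t,t)\to D(k)$ as $t\to\pm\infty$.

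Several ideas come from earlier work. The model for a formula written directly in terms of the data is G\'erard's formula for the Benjamin-Ono equation \cite{Gerard}. Pfaffian solutions of NV were obtained from Moutard transformations by Athorne and Nimmo \cite{AN}, and the singularities in \cite{TT} are zeros of such a function. Airy functions were used as Moutard seeds for the hyperbolic NV equation in \cite{YY}. Our kernel is an antiderivative of a matrix version of the Airy kernel, and \eqref{TW} below is an identity familiar from Tracy and Widom \cite{TW}. We estimate determinants with potentials of negative regularity in the manner of Killip and Vi\c{s}an \cite{KV}.

Section \ref{sec:pre} collects known facts. In Section \ref{sec:green} we construct $\G$, and in Section \ref{sec:pf} we study $P$, deferring one estimate to Appendix \ref{app}. Theorems \ref{thm:formula} and \ref{thm:global} are proved in Section \ref{sec:solve}, and Theorem \ref{thm:blowup} in Section \ref{sec:super}. Section \ref{sec:open} lists what remains open.

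\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Potentials are real unless stated otherwise. We write $\jb z=(1+|z|^2)^{1/2}$, $L^2_\rho=\jb z^{-\rho}L^2$, $q^{1/2}=|q|^{1/2}\operatorname{sgn}q$, and
\[
\kappa(z)=(1+|z|)^{1/2},\qquad\ell(r)=\log(1+1/r),\qquad\|f\|_{s,\kappa}^2=\int(\kappa^2+|\xi|^2)^s|\hat f|^2 .
\]
An integral operator is denoted by the same letter as its kernel. The operator $\dbar^{-1}$ is convolution with $1/(\pi z)$.

\subsection{The Cauchy problem}
The following result is the only dispersive estimate we use.

\begin{theorem}[{\cite[Theorem 1.1]{CCR}}]\label{thm:local}
For $s>-1$ and $R>0$ there is $T>0$ such that the smooth solutions with data $q_0\in H^\infty$, $\|q_0\|_{H^s}<R$, exist on $[-T,T]$. The solution map extends to an analytic map from this ball of $H^s$ to $C([-T,T];H^s)$.
\end{theorem}

``Solution'' always refers to this extension. If $T_+<\infty$, the $H^s$ norm is unbounded on $[0,T_+)$. If $T<T_+$, the solution map into $C([0,T];H^s)$ is defined and Lipschitz near $q_0$. We need nothing stronger than Lipschitz dependence, so for $s>-3/4$ one can use \cite[Theorem 1]{AG} instead.

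\begin{lemma}\label{lem:persist}
\begin{itemize}
\item[(i)] The times $T_\pm$ do not depend on $s$.
\item[(ii)] If $q_0\in\calS$, then $q\in C^1((T_-,T_+);\calS)$.
\item[(iii)] If $q_0$ is of nonnegative type, then so is $q(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $0<\alpha<1$ and any $h_0>0$,
\[
\|f\|_{H^{s+\alpha}}^2\asymp\|f\|_{H^s}^2+\int_{|h|<h_0}\|f(\cdot+h)-f\|_{H^s}^2|h|^{-2-2\alpha}\,dm(h).
\]
The flow is locally Lipschitz in $H^s$ and commutes with translations. So if $q_0\in H^{s+\alpha}$, this norm of $q(t)$ is bounded on compact subintervals of the $H^s$ lifespan. Now iterate.

(ii) By (i), all derivatives of $u$ are bounded on compact time intervals. Regard \eqref{NV} as a linear equation for $q$ and put $e_{N,n}=\sum_{j\le n}\int\jb z^N|\nabla^jq|^2$. Integration by parts, justified by truncating the weight, gives $|\dot e_{N,n}|\lesssim e_{N,n}+e_{N-1,n+1}$. Induct on $N$.

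(iii) Mollification preserves nonnegative type, so we may assume $q_0\in H^\infty$. The equation $\psi_t=(\dee^3+\dbar^3-3u\dee-3\bar u\dbar)\psi$ is then solvable forward and backward in real $H^\infty$, by energy estimates. Integration by parts gives
\[
2\int(L\psi)(\dee^3\psi-3u\dee\psi)=-\int\big(\dee^3q-3\dee(uq)\big)\psi^2 .
\]
Adding the complex conjugate shows that $\int\psi L\psi$ is conserved.
\end{proof}

\subsection{Regularized determinants}
For a Hilbert-Schmidt operator $K$ with eigenvalues $\lambda_j$, let $\det_2(1-K)=\prod(1-\lambda_j)e^{\lambda_j}$. This is an entire function of $K$, bounded and Lipschitz on bounded sets, and it vanishes exactly when $1-K$ is not invertible \cite[Chapter 9]{Simon}. Its logarithmic derivative is $-\tr\big(((1-K)^{-1}-1)\dot K\big)$. We use freely that $XY$ and $YX$ have the same nonzero spectrum, with the same algebraic multiplicities.

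\begin{lemma}\label{lem:sqrt}
Let $f_n$ be entire functions with $f_n(0)=1$. If $f_n^2$ converges locally uniformly, then so does $f_n$.
\end{lemma}

\begin{proof}
The sequence is normal, and its limit points have the same square and the same value $1$ at the origin.
\end{proof}

\subsection{Faddeev's determinant}\label{sec:faddeev}
For $k\neq0$, Faddeev's fundamental solution of $\dee\dbar$ is
\begin{equation}\label{Gk}
G_k(z)=\frac2\pi\re\int_\infty^z\frac{e^{ik\zeta}}\zeta\,d\zeta=\frac2\pi\Big(\log|kz|+\gamma+\re\sum_{n\ge1}\frac{(ikz)^n}{n\,n!}\Big).
\end{equation}
The path comes from a direction in which $e^{ik\zeta}$ decays, and $\gamma$ is Euler's constant. The real function $g_k=G_k/|e^{ikz}|$ satisfies $|g_k(z)|\lesssim\ell(|kz|)$. For $q\in L^2_\rho$, $\rho>1$, we define
\[
D(k)=D(k;q)={\det}_2\big(1-|q|^{1/2}g_k\,q^{1/2}\big).
\]
It is real and continuous in $(k,q)$. Since $g_{-k}(z)=g_k(-z)$, transposition gives $D(k;q)=D(-k;q)=D(k;q(-\,\cdot))$.

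We will also use a Liouville theorem of Brown and Uhlmann.

\begin{theorem}[{\cite[Corollary 3.11]{BU}}]\label{thm:BU}
If $\nu\in L^p(\C)\cap L^2_{\mathrm{loc}}$ for some $p\in[1,\infty)$, and $\dbar\nu=b\bar\nu$ with $b\in L^2(\C)$, then $\nu=0$.
\end{theorem}

\section{A Green's function built from Airy functions}\label{sec:green}

Let $\omega=e^{2\pi i/3}$ and $V=\{(v_0,v_1,v_2)\in\R^3:v_0+v_1+v_2=0\}$. The alternating form
\[
[v,v']=-2\pi(v_0v_1'-v_1v_0')
\]
on $V$ is invariant under the cyclic shift $(\Sigma v)_j=v_{j+1}$. We extend it bilinearly to $V_\C$ and put $(b\otimes b')v=b\,[v,b']$. When $b,b'$ are functions, $b$ is evaluated at $z$ and $b'$ at $w$. Define
\[
a_j(z)=-i\omega^j\Ai(\omega^jz),\qquad\phi(z)=2\re\int_0^za(\zeta)\,d\zeta .
\]
The connection and Wronskian formulas for $\Ai$ \cite[\S9.2]{DLMF} give
\[
a(z)\in V_\C,\qquad a''=za,\qquad[a,a']=i,\qquad\dee\phi=a .
\]
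Let $\infty_j$ denote infinity in the direction $\omega^{-j}$, where $a_j$ decays. Since $\int_0^\infty\Ai$ is real, $\phi_j(z)=2\re\int_{\infty_j}^za_j$.

The kernel $U=i(a'\otimes a-a\otimes a')$ is holomorphic in $(z,w)$. It maps $a(w),a'(w)$ to $a(z),a'(z)$, so $U(w,w)=1$. With $c=1/(2\pi i)$, we define for $v\in V$
\begin{equation}\label{G}
\big(\G(z,w)v\big)_j=2\re\int_{\infty_j}^z\Big(\frac{U(\zeta,w)v}{\pi(\zeta-w)}+c\,a(\zeta)[v,\phi(w)]\Big)_j\,d\zeta .
\end{equation}
The residue at $\zeta=w$ is real, so the choice of path does not matter.

These functions grow exponentially, and we measure them in a norm that depends on the point. Using the principal branch, let
\[
E_j(z)=\exp\big(-\tfrac23\re(\omega^jz)^{3/2}\big),\qquad|v|_z^2=\sum_j|v_j|^2E_j(z)^{-2}.
\]
Call $j$ \emph{admissible} at $z$ if $|\arg(\omega^jz)|\le2\pi/3$. At every $z$ there are two admissible indices $j,j'$ with $E_jE_{j'}=1$, and the third weight equals $\max(E_j,E_{j'})$. Put $\N(z)v=(v_j/E_j,\,v_{j'}/E_{j'})$. Then
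\[
|v|_z\asymp|\N(z)v|,\qquad[v,v']=\pm2\pi\det(\N(z)v,\N(z)v').
\]
So the bracket identifies $|\cdot|_z$ with its dual norm, up to constants. Since $|\nabla\log E_j|\le\kappa$, the norms $|\cdot|_z$ are comparable on discs of radius $O(1/\kappa)$. The asymptotics of $\Ai$ \cite[\S9.7]{DLMF} give
\begin{equation}\label{abounds}
|a(z)|_z\lesssim\kappa(z)^{-1/2},\qquad|a'(z)|_z\lesssim\kappa(z)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:ray}
We have $|\phi(z)|_z\lesssim\kappa(z)^{-3/2}$. If $j$ is admissible at $z$, and $\kappa=\kappa(z)$, $\kappa'=\kappa(w)$, then
\[
|(\G(z,w)v)_j|\lesssim E_j(z)|v|_w\Big(\big(\sqrt{\kappa/\kappa'}+\sqrt{\kappa'/\kappa}\big)\,\ell(\kappa|z-w|)+(\kappa\kappa')^{-3/2}\Big).
\]
\end{lemma}

\begin{proof}
We treat $j=0$; the other cases are rotations of this one. Integrate along $\zeta=z+re$, $r\ge0$, where $e=e^{\pm i\pi/12}$ is chosen to make an angle of at least $\pi/12$ with $w-z$. On this ray
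\[
|\zeta-w|\gtrsim|z-w|+r,\qquad|\zeta|\gtrsim|z|+r,\qquad|\arg\zeta|\le2\pi/3 .
\]
Hence $\frac d{dr}\log E_0(\zeta)=-\re(e\zeta^{1/2})\le-\cos(5\pi/12)|\zeta|^{1/2}$, and so $E_0(\zeta)\lesssim E_0(z)e^{-c_0\kappa r}$ for some $c_0>0$. Also $(\kappa(\zeta)/\kappa)^{\pm2}\le1+r$. Both claims follow from \eqref{abounds} and the bound $\int_0^\infty e^{-c_0\kappa r}(d+r)^{-1}dr\lesssim\ell(\kappa d)$.
\end{proof}

Let $\A=\dee^3+\dbar^3-z\dee-\bar z\dbar$. Then $\A\phi=0$ and $\A a=a$, and the transpose of $\A$ is $2-\A$.

\begin{lemma}\label{lem:ident}
The kernel $\G(z,w)$ maps $V$ to $V$. The difference $\G-\frac2\pi\log|z-w|$ is smooth, and harmonic in each variable. Moreover,
\begin{gather}
\dee_z\G=\frac U{\pi(z-w)}+c\,a\otimes\phi,\qquad\dee_w\G=-\frac U{\pi(z-w)}-c\,\phi\otimes a,\label{dG}\\
[v',\G(z,w)v]=[\G(w,z)v',v],\label{sym}\\
(\A_z+\A_w)\G=0\quad\text{in the sense of distributions.}\label{AG}
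\end{gather}
\end{lemma}

\begin{proof}
Put $F_0=U/(\pi(z-w))$. From $a''=za$ we get
\begin{equation}\label{TW}
(\dee_z+\dee_w)F_0=\tfrac i\pi\,a\otimes a=-2c\,a\otimes a .
\end{equation}
Let $F=F_0+c\,a\otimes\phi$ and $\Pi=c(a\otimes\phi-\phi\otimes a)$. By \eqref{TW} and $\bar c=-c$,
\[
(\dee_z+\dee_w)F=\dee_z\Pi,\qquad(\dee_z+\dee_w)\bar F=\dbar_z\Pi .
\]
Translate $z$, $w$ and the path in \eqref{G} together, and differentiate. This gives $(\dee_z+\dee_w)\G=\Pi$, component by component. Since $\dee_z\G=F$, we obtain \eqref{dG}, and with it the claims of smoothness and harmonicity.

By \eqref{dG}, $\sum_j(\G(z,w)v)_j$ is a linear functional of $v$ that does not depend on $(z,w)$. The relation $\omega a(\omega z)=\Sigma a(z)$ gives $\G(\omega z,\omega w)\Sigma=\Sigma\G(z,w)$, so this functional is $\Sigma$-invariant. It vanishes because $1+\Sigma+\Sigma^2=0$ on $V$.

Next, let $\beta(v',v)$ be the left side of \eqref{sym} minus the right side. The adjoint of $b\otimes b'$ with respect to the bracket is $-b'\otimes b$, so the adjoint of $U(w,z)$ is $U(z,w)$. By \eqref{dG}, $\beta$ is therefore independent of $(z,w)$. Exchanging $z$ and $w$ shows that $\beta$ is symmetric. Suppose $v_j=0$. Then $[v,b]$ is a multiple of $b_j$. Let $z,w\to\infty_j$ along the ray, with $|z-w|=1$. Since $|v|_w\lesssim E_j(w)$ there, Lemma \ref{lem:ray} shows that both terms of $\beta(v,v)$ tend to zero. A quadratic form on a plane that vanishes on three lines is zero, which proves \eqref{sym}.

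Finally, \eqref{dG} and \eqref{TW} give
\[
(\dee_z^3-z\dee_z+\dee_w^3-w\dee_w)\G=(\dee_z-\dee_w)(\dee_z+\dee_w)F_0-U/\pi=0 .
\]
Adding the complex conjugate proves \eqref{AG}.
\end{proof}

\begin{corollary}\label{cor:bound}
We have $|\G(z,w)v|_z\lesssim\Gamma(z,w)|v|_w$, where
\[
\Gamma(z,w)=\ell\big(\sqrt{\kappa(z)\kappa(w)}\,|z-w|\big)+(\kappa(z)\kappa(w))^{-3/2}.
\]
\end{corollary}

\begin{proof}
By \eqref{sym} we may assume $\kappa(z)\ge\kappa(w)$, and we apply Lemma \ref{lem:ray}. The claim is immediate if $\kappa(z)\le2\kappa(w)$. Otherwise $|z-w|\ge3$, and we use $\ell(r)\asymp1/r$ for $r\geq1$.
\end{proof}

Let $\calS_E$ be the space of smooth $V_\C$-valued functions $f$ such that $|\nabla^nf(z)|_z$ is rapidly decreasing for every $n$.

\begin{lemma}\label{lem:invert}
Suppose that $h$ is smooth, $\dbar h\in\calS_E$, and $|h(z)|_z=O(|z|^{-2})$. Then $\G\dee\dbar h=h$ and $\int[\dee\dbar h,a]=\int[\dee\dbar h,\bar a]=0$.
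\end{lemma}

\begin{proof}
By \eqref{abounds}, $[h,a]$ and $[h,a']$ are $o(1/|z|)$. Integrating by parts and using \eqref{dG} and the Cauchy-Pompeiu formula, we find
\[
\G\dee\dbar h(z)=\int\frac{\dbar_w\big(U(z,w)h(w)\big)}{\pi(z-w)}\,dm(w)+c\,\phi(z)\int\dbar[h,a]=h(z).
\]
Similarly, $\int[\dee\dbar h,a]=-\int\dbar[h,a']=0$ and $\int[\dee\dbar h,\bar a]=\int\dee[\dbar h,\bar a]=0$.
\end{proof}

\section{Properties of the Pfaffian}\label{sec:pf}

\subsection{Definition and continuity}
For $Q\in L^2_\rho$, $\rho>1$, consider $K_Q=|Q|^{1/2}\G\,Q^{1/2}$ on the space with norm $(\int|f(z)|_z^2)^{1/2}$. By Corollary \ref{cor:bound},
\begin{equation}\label{HS}
\|K_Q\|_{\HS}^2\lesssim\iint|Q(z)|\,\Gamma(z,w)^2\,|Q(w)|<\infty .
\end{equation}
Put $d(Q)=\det_2(1-K_Q)$. The next lemma, proved in Appendix \ref{app}, extends $d$ to rough and slowly decaying potentials. In the rest of this subsection, $-1<s\le0$ and $\sigma=(1+s)/4$.

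\begin{lemma}\label{lem:HS}
There is a linear map $Q\mapsto\widetilde K_Q$ from complex $H^s$ to the Hilbert-Schmidt operators on a fixed Hilbert space such that
\[
\|\widetilde K_Q\|_{\HS}\lesssim\|\jb z^{-\sigma}Q\|_{H^s}.
\]
For real $Q\in C_c^\infty$, the operators $\widetilde K_Q$ and $K_Q$ have the same nonzero eigenvalues, with multiplicities.
\end{lemma}

Thus $d(Q)=\det_2(1-\widetilde K_Q)$ is an entire function on $H^s$, Lipschitz on bounded sets. By density, the definitions agree wherever more than one applies.

\begin{lemma}\label{lem:pf}
For real $Q\in H^s$, the function $\lambda\mapsto d(\lambda Q)$ is the square of an entire function $f_Q$ that is real on $\R$ and has $f_Q(0)=1$. The function $\Pf(Q):=f_Q(1)$ is uniformly continuous on bounded sets of $H^s$.
\end{lemma}

\begin{proof}
Let $Q\in C_c^\infty$. Then $d(\lambda Q)=\det_2(1-\lambda Q\G)$ on $L^2$ of a large square. Approximate $Q$ and $\G$ by their averages over a fine grid, and let $J$ be the matrix of the bracket in a basis of $V$. By \eqref{sym}, the resulting matrix $(QJ^{-1})(J\G)$ is a product $XY$ of real antisymmetric matrices. Hence
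\[
\det(1-\lambda XY)=\det\begin{pmatrix}\lambda X&1\\-1&-Y\end{pmatrix}
\]
is the square of a real polynomial, namely a Pfaffian. The regularizing factor $e^{\lambda\tr XY}$ is also a square. Lemma \ref{lem:sqrt} lets us refine the grid, and then pass to general $Q$.

If $Q_n,Q_n'$ are bounded and $Q_n-Q_n'\to0$, then $f_{Q_n}$ and $f_{Q_n'}$ are normal sequences whose squares have the same limit along any convergent subsequence. So $f_{Q_n}-f_{Q_n'}\to0$, which is uniform continuity.
\end{proof}

This defines the function $P$ of \eqref{P}.

\begin{lemma}\label{lem:P}
Let $q_0\in H^s$ and $|t|\le T$, and put $n(x)=\|\jb{\cdot-x}^{-\sigma}q_0\|_{H^s}$.
\begin{itemize}
\item[(i)] $\|\widetilde K_{Q_{x,t}}\|_{\HS}\lesssim_T|\delta|^{1+s}n(x)$. The function $n$ is bounded, vanishes at infinity, and lies in $L^p$ for $p>2/\sigma$.
\item[(ii)] The map $q_0\mapsto P-1$ is continuous from $H^s$ to $C_0(\C\times[-T,T])$, and $P(\cdot,0)=1$.
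\item[(iii)] $P(x,t)^2$ is H\"older continuous in $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By scaling,
\[
\|\jb z^{-\sigma}Q_{x,t}\|_{H^s}=|\delta|^{1+s}\,\big\|m\,\jb{\cdot-x}^{-\sigma}q_0\big\|_{s,1/|\delta|},\qquad m=\Big(\frac{\jb{\cdot-x}}{\jb{(\cdot-x)/\delta}}\Big)^\sigma .
\]
Since $|m|+|\delta\nabla m|\lesssim_T1$, multiplication by $m$ is bounded in this norm, and the norm is dominated by that of $H^s$. Next, a partition of unity gives $n(x)^2\lesssim\sum_{j\in\mathbb Z^2}\jb{j-x}^{-2\sigma}c_j$ with $\sum c_j\lesssim\|q_0\|_{H^s}^2$. This implies the claims about $n$.

(ii) The map $(x,t)\mapsto Q_{x,t}\in H^s$ is continuous, and $\|Q_{x,t}\|_{H^s}\lesssim_T|\delta|^{1+s}\|q_0\|_{H^s}$. Apply Lemma \ref{lem:pf}. The limit at infinity follows from (i) and Lemma \ref{lem:sqrt}.

(iii) For $-1<s'<s$ we have $\|q_0(\cdot+h)-q_0\|_{H^{s'}}\lesssim|h|^{s-s'}$, and $d$ is Lipschitz on bounded sets of $H^{s'}$.
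\end{proof}

\subsection{The large-time limit}

\begin{proposition}\label{prop:limit}
Let $q_0\in L^2_\rho$, $\rho>1$, and $k^6\notin(-\infty,0]$. Then
\[
\lim_{t\to\pm\infty}P(3k^2t,t)=D(k).
\]
\end{proposition}

\begin{proof}
Replacing $q_0$ by $q_0(-\,\cdot)$ if necessary, we may take $t\to+\infty$. With $x=3k^2t$, put $\zeta_z=(z-x)/\delta=-k^2\delta^2+z/\delta$. Then $K_{Q_{x,t}}$ is similar to the operator on $L^2(\C;\C^2)$ with kernel
\[
|q_0(z)|^{1/2}M_\delta(z,w)\,q_0(w)^{1/2},\qquad M_\delta(z,w)=\N(\zeta_z)\,\G(\zeta_z,\zeta_w)\,\N(\zeta_w)^{-1}.
\]

We first find a majorant. For $\delta\ge1$ we have $\kappa(\zeta_z)/\delta\gtrsim_k\jb z^{-1/3}$. Indeed, the left side is at least $|k|/\sqrt2$ when $|z|\le|k|^2\delta^3/2$, and it is always at least $1/\delta$. By Corollary \ref{cor:bound},
\[
|M_\delta(z,w)|\lesssim_k\ell(|z-w|)+\log(2+|z|)+\log(2+|w|).
\]
This is square integrable against $|q_0(z)q_0(w)|$.

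We next compute the pointwise limit. By the hypothesis on $k$, exactly two indices $j,j'$ are admissible near the ray through $-k^2$. The Airy asymptotics give, locally uniformly in $z$ and $w$,
\[
\frac{a_j'(\zeta_z)}{\delta\,a_j(\zeta_z)}\to\lambda_j,\qquad\frac{a_j(\zeta_z)}{a_j(\zeta_w)}\to e^{\lambda_j(z-w)},\qquad\frac{E_j(\zeta_z)}{E_j(\zeta_w)}\to|e^{\lambda_j(z-w)}| .
\]
The same holds for $j'$, and $\{\lambda_j,\lambda_{j'}\}=\{\pm ik\}$. Also $|a_j|/E_j\asymp|a_{j'}|/E_{j'}$. In the coordinates $(v_j,v_{j'})$ we have $U(\zeta_z,\zeta_w)=W(\zeta_z)W(\zeta_w)^{-1}$, where $W$ has columns $a$ and $a'$, and
\[
W=\diag(a_j,a_{j'})\left(\begin{pmatrix}1&\lambda_j\\1&-\lambda_j\end{pmatrix}+o(1)\right)\diag(1,\delta).
\]
Therefore
\[
\N(\zeta_w)\,U(\zeta_z,\zeta_w)\,\N(\zeta_w)^{-1}\to\diag\big(e^{\lambda_j(z-w)},e^{-\lambda_j(z-w)}\big).
\]
Insert this in \eqref{G}, using the rays of Lemma \ref{lem:ray}. Since $\kappa(\zeta_z)\sim|k|\delta$, the exponential bound in that proof justifies dominated convergence. The term containing $\phi$ contributes $O(\delta^{-3})$. By \eqref{Gk}, $M_\delta(z,w)$ tends to the diagonal matrix with entries $g_{\pm k}(z-w)$.

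The operators thus converge in Hilbert-Schmidt norm. Hence $d(\lambda Q_{x,t})$ converges, locally uniformly in $\lambda$, to the square of $\det_2(1-\lambda|q_0|^{1/2}g_kq_0^{1/2})$. Lemma \ref{lem:sqrt} finishes the proof.
\end{proof}

\section{Solving the Novikov-Veselov equation}\label{sec:solve}

By symmetry we consider only $t>0$. By Lemma \ref{lem:persist}(i) we may assume $-1<s\le0$.

\subsection{A conservation law}
Let $Q\in\calS$ satisfy $d(Q)\ne0$. Then $1-\G Q$ is invertible on the space of continuous functions with $|f(z)|_z$ bounded, because $\G Q^{1/2}$ maps the $L^2$ space of Section \ref{sec:pf} into this space. Define
\[
\Phi=(1-\G Q)^{-1}\phi,\qquad I(Q)=\int Q\,[\Phi,a],\qquad I_0(Q)=\int Q\,[\phi,a].
\]
The function $\Phi$ is $V$-valued and solves $\dee\dbar\Phi=Q\Phi$. Interior estimates on discs of radius $1/\kappa$ show that each $|\nabla^n\Phi(z)|_z$ grows at most polynomially. So $Q\Phi\in\calS_E$, and then \eqref{dG} shows that $|\dee\Phi(z)|_z$ is bounded.

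\begin{lemma}\label{lem:dx}
At $h=0$ we have $\dee_h\log|\Pf(Q(\cdot+h))|=-c\,\big(I(Q)-I_0(Q)\big)$.
\end{lemma}

\begin{proof}
Both sides are continuous in $Q\in\calS$, so we may take $Q\in C_c^\infty$ and work on a disc. There $d(Q(\cdot+h))=\det_2(1-\G(\cdot-h,\cdot-h)Q)$. By \eqref{dG}, the derivative $\dee_h$ of this kernel is $-c(a\otimes\phi-\phi\otimes a)Q$. With $M=(1-\G Q)^{-1}-1$ we get
\[
\dee_h\log d=c\int Q\big([Ma,\phi]-[M\phi,a]\big).
\]
By \eqref{sym}, $\int Q[Ma,\phi]=\int Q[a,M\phi]$. So the right side equals $-2c\int Q[\Phi-\phi,a]$.
\end{proof}

Now let $q\in C^1([0,t];\calS)$ solve \eqref{NV}, and fix $x$. For $0\le\tau<t$ put
\[
\delta=(3(t-\tau))^{1/3},\qquad Q^\tau(z)=\delta^2q(x+\delta z,\tau).
\]

\begin{lemma}\label{lem:conserved}
The quantity $I(Q^\tau)/\delta$ is constant on every interval where $d(Q^\tau)\ne0$.
\end{lemma}

\begin{proof}
Let a dot denote $\delta^3\dee_\tau$, so that $\dot\delta=-\delta$. Writing $Q=Q^\tau$ and $u=\dbar^{-1}\dee Q$, we have
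\[
\dot Q=(\A-2)Q-3\dee(uQ)-3\dbar(\bar uQ).
\]
The equation $\dee\dbar\Phi=Q\Phi$ implies
\begin{align*}
(\dee\dbar-Q)(\dee^3\Phi-3u\dee\Phi)&=\big(\dee^3Q-3\dee(uQ)\big)\Phi,\\
(\dee\dbar-Q)(z\dee\Phi)&=(Q+z\dee Q)\Phi .
\end{align*}
Put $h=u\dee\Phi$ and $\Xi=\A\Phi-3h-3\bar h$. These identities and their conjugates give
\begin{equation}\label{manakov}
(\dee\dbar-Q)\Xi=\dot Q\Phi .
\end{equation}

Let $f=Q\Phi$, so that $\Phi=\phi+\G f$. By \eqref{AG}, $\A\Phi=\G(\A-2)f$. Lemma \ref{lem:invert} applies to $h$, because $u=O(|z|^{-2})$ and $\dbar h=\dee Q\,\dee\Phi+uQ\Phi\in\calS_E$. Hence
\[
\Xi=\G g,\qquad g=(\A-2)f-3\dee\dbar(h+\bar h)\in\calS_E,
\]
and \eqref{manakov} reads $\dot Q\Phi=g-Q\G g$. Differentiating the equation for $\Phi$ gives
\[
(1-\G Q)\dot\Phi=\G\dot Q\Phi=(1-\G Q)\G g .
\]
So $\dot\Phi=\G g$ and $\dot f=g$. Using Lemma \ref{lem:invert} once more, we conclude that
\[
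\dot I=\int[g,a]=\int[(\A-2)f,a]=-\int[f,\A a]=-I .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:endpoint}
We have
\[
\lim_{\tau\uparrow t}\frac{I(Q^\tau)}\delta=i\pi\,\dbar^{-1}q(x,t),\qquad\frac{I_0(Q^\tau)}\delta=i\pi\,\big(\dbar^{-1}S(t-\tau)q(\tau)\big)(x).
\]
\end{lemma}

\begin{proof}
The function $\theta=[\phi,a]$ satisfies $|\theta|\lesssim\kappa^{-2}$, $\dee^2\theta=z\theta+i$ and $\dbar\theta=[\bar a,a]$. The last two relations give $\A\theta=\theta$. Put $\theta_\delta(z)=\delta^{-1}\theta(z/\delta)$. Then
\[
|\theta_\delta|\lesssim1/|z|,\qquad z\theta_\delta=\delta^3\dee^2\theta_\delta-i,\qquad\dee_\tau\theta_\delta=(\dee^3+\dbar^3)\theta_\delta .
\]
The first two properties show that $\theta_\delta\to-i/z$ in $\calS'$ as $\delta\to0$. Therefore
\[
I_0(Q^\tau)/\delta=\int q(x+z,\tau)\,\theta_\delta(z)\,dm(z)\to i\pi\,\dbar^{-1}q(x,t).
\]
The third shows that the pairing of $\theta_\delta$ with a solution of the linear equation is constant in time. This gives the formula for $I_0$.

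It remains to show that $I-I_0=o(\delta)$. We have $\int|Q^\tau|\kappa^{-3}\lesssim\delta^{3/2}$ and $\int|Q^\tau|\kappa^{-1}\lesssim\delta^{1/2}$. By \eqref{HS} and dominated convergence,
\[
\|K_{Q^\tau}\|_{\HS}^2\lesssim\iint|q(z,\tau)q(w,\tau)|\,\ell(|z-w|/\delta)^2+\delta^3\to0 .
\]
Since $|Q|^{1/2}(\Phi-\phi)=K_Q(1-K_Q)^{-1}|Q|^{1/2}\phi$, the Cauchy-Schwarz inequality gives $|I-I_0|\lesssim\|K_{Q^\tau}\|\,\delta^{3/4}\delta^{1/4}=o(\delta)$.
\end{proof}

\subsection{The solution formula}

\begin{proposition}\label{prop:formula}
If $q_0\in H^s$ and $0\le t<T_+$, then $P(\cdot,t)>0$ and \eqref{formula} holds.
\end{proposition}

\begin{proof}
We use the following consequence of the embedding $H^{s+2}\subset L^\infty$ and the maximum principle. If $F$ is continuous and $|F|\le1$ for $|x|\ge R$, then
\begin{equation}\label{max}
\|F\|_\infty\le1+C_R\|\dee\dbar F\|_{H^s}.
\end{equation}

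First let $q_0\in\calS$, and put $P_\tau(x)=\Pf(Q^\tau)$. By Lemma \ref{lem:P}(ii), $P_\tau-1$ is a continuous function of $\tau\in[0,t]$ with values in $C_0(\C)$, and it vanishes at $\tau=t$. Suppose that $P_\tau>0$ on $\C$ for all $\tau\in(\tau_0,t)$. Since $ci\pi=1/2$, Lemmas \ref{lem:dx}--\ref{lem:endpoint} give
\[
\dee_x\log P_\tau=-c\,\frac{I(Q^\tau)-I_0(Q^\tau)}\delta=-\frac12\,\dbar^{-1}\big(q(t)-S(t-\tau)q(\tau)\big)
\]
on this interval. By \eqref{max}, $\log P_\tau$ is bounded uniformly in $\tau$. So $\inf P_{\tau_0}>0$, and the interval can be enlarged unless $\tau_0=0$. At $\tau=0$ we obtain \eqref{formula}.

In general, approximate $q_0$ in $H^s$ by Schwartz data. The solutions converge in $C([0,t];H^s)$, and the functions $P$ converge uniformly. By \eqref{max} their logarithms are uniformly bounded, so we can pass to the limit.
\end{proof}

To continue a solution while $P$ is positive, we need a Sobolev bound on $\dee\dbar\log P$. We obtain it from analyticity in the data.

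\begin{proposition}\label{prop:lifespan}
If $q_0\in H^s$ and $P>0$ on $\C\times[0,T]$, then $T_+>T$.
\end{proposition}

\begin{proof}
Let $Z$ be the set of data satisfying the hypothesis, and $Z'$ the set of data with $T_+>T$. Both are open, and $0\in Z'\subset Z$. Each $q_0\in Z$ is joined to $0$ in $Z$ by the continuous curve $\mu^2q_0(\mu\,\cdot)$, $0\le\mu\le1$, whose Pfaffian is $P(\mu x,\mu^3t)$. So $Z$ is connected, and hence polygonally connected. It therefore suffices to prove the following claim. If the segment $q_0^\lambda=p_0+\lambda p_1$, $0\le\lambda\le1$, lies in $Z$, and $q_0^\lambda\in Z'$ for $\lambda<1$, then $q_0^1\in Z'$.

All bounds below are uniform in $t\in[0,T]$. By Lemma \ref{lem:P}, there is a rectangle $\Omega\supset[0,1]$ in $\C$ on which $d(Q^\lambda_{x,t})$ is bounded and has real part bounded below by a positive constant, uniformly in $x$. Thus $F_\lambda(x,t)=\frac12\log d(Q^\lambda_{x,t})$ is bounded and holomorphic in $\lambda\in\Omega$.

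Let $n$ be the sum of the functions of Lemma \ref{lem:P} for $p_0$ and $p_1$, and fix an integer $N>1/\sigma$. Where $n(x)$ is small, the series
\[
\log{\det}_2(1-K)=-\sum_{m\ge2}\frac{\tr K^m}m
\]
shows that $F_\lambda(x,t)$ is a polynomial in $\lambda$ of degree less than $N$, up to an error $O(n(x)^N)$. Let $H_\lambda$ be $F_\lambda$ minus its Lagrange interpolation polynomial in $\lambda$ at $N$ fixed nodes in $[0,1/2]$. Then $|H_\lambda(x,t)|\lesssim n(x)^N$ for all $x$. So $H_\lambda(\cdot,t)$ is a bounded holomorphic function from $\Omega$ to $L^2$.

Fix $0<\eta<1/2$. By Proposition \ref{prop:formula} and compactness, $\dee\dbar H_\lambda$ is bounded in $H^s$ for $\lambda\in[0,1-\eta]$. For dyadic $M\ge1$, let $y_M(\lambda)$ be the $L^2$ norm of the part of $\dee\dbar H_\lambda$ with frequencies $M\le\jb\xi<2M$. Then $\log y_M$ is subharmonic, and
\[
y_M\lesssim M^2\ \text{ on }\Omega,\qquad y_M\lesssim_\eta M^{-s}\ \text{ on }[0,1-\eta].
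\]
The two-constants theorem gives $y_M(1)\lesssim_\eta M^{2(1-\vartheta)-s\vartheta}$. Here $\vartheta$ is the harmonic measure of the slit in $\Omega\setminus[0,1-\eta]$, evaluated at $1$. By Beurling's estimate, $\vartheta\to1$ as $\eta\to0$.

Hence $\dee\dbar H_1$, and therefore $\dee\dbar F_1$, is bounded in $H^{s'}$ for every $s'<s$. Take $s'>-1$. If the solution with data $q_0^1$ had $T_+\le T$, then \eqref{formula} would bound it in $H^{s'}$ on $[0,T_+)$. This is impossible by Lemma \ref{lem:persist}(i).
\end{proof}

Propositions \ref{prop:formula} and \ref{prop:lifespan} together prove Theorem \ref{thm:formula}.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Suppose that $T=T_+<\infty$. By Proposition \ref{prop:lifespan}, $P(x_0,T)=0$ for some $x_0$. Write $r=|x-x_0|$, and choose $R$ so that $|\log P|\le1$ for $r\ge R$ and $0\le t\le T$. Let $\chi$ be a smooth cutoff which equals $1$ for $r\le R$ and is supported in $r<2R$. For large $N$ put
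\[
\varphi_N=\chi\,\big(\min\{N,\log(3R/r)\}\big)^{1/2}.
\]
Then $\int|\dee\varphi_N|^2\lesssim\log N$. The functions $\varphi_N^2$ are bounded in $W^{1,p}$ for every $p<2$, and hence in $H^{-s}$. Moreover,
\[
\dee\dbar(\varphi_N^2)=-\tfrac\pi2\,m_N+b .
\]
Here $m_N$ is the uniform probability measure on the circle $r=3Re^{-N}$, and $b$ is a fixed smooth function supported in $R\le r\le2R$.

For $t<T$, Lemma \ref{lem:persist}(iii) and \eqref{formula} give
\[
0\le\int|\dee\varphi_N|^2+q(t)\varphi_N^2\le C\log N+\pi\int\log P(\cdot,t)\,dm_N,
\]
with $C$ independent of $t$ and $N$. By Lemma \ref{lem:P}(iii), $P(\cdot,T)\lesssim e^{-\eps N}$ on the circle for some $\eps>0$. Letting $t\uparrow T$, we obtain $\pi\eps N\le C\log N+C$. This is false for large $N$.
\end{proof}

\section{Supercritical potentials}\label{sec:super}

In this section we show that $D$ takes negative values for most supercritical potentials. Let
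\[
G_0(z)=\tfrac2\pi\log|z|,\qquad b=b(k)=\tfrac2\pi(\log|k|+\gamma).
\]
When $1-G_0q$ is invertible, we put $\psi_0=(1-G_0q)^{-1}1$ and $\alpha=\int q\psi_0$. Then $L\psi_0=0$. If $\psi_0$ has no zeros, then $q$ is of nonnegative type, since $\int|\dee\varphi|^2+q\varphi^2=\int\psi_0^2|\dee(\varphi/\psi_0)|^2$. By the formula for rank-one perturbations,
\begin{equation}\label{rankone}
\big\|(1-(G_0+b)q)^{-1}\big\|=O(|b|),\qquad(1-(G_0+b)q)^{-1}1=\frac{\psi_0}{1-\alpha b}
\end{equation}
as $k\to0$. In the first two lemmas the operators act on functions on a large disc.

The first lemma is close in spirit to \cite[Proposition 5.4]{MP}.

\begin{lemma}\label{lem:zero}
Let $q\in C_c^\infty$ be supercritical, and suppose that $1-G_0q$ is invertible. Then $D(k)=0$ for some $k\neq0$.
\end{lemma}

\begin{proof}
Suppose not. Then $\psi(\cdot,k)=(1-G_kq)^{-1}e^{ikz}$ is smooth in $k\ne0$. By \eqref{Gk}, $\dbar_kG_k(z)=e^{-i\bar k\bar z}/(\pi\bar k)$. Since $G_k$ is real, we get the usual equation
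\[
\dbar_k\psi=\mathbf s(k)\,\bar\psi,\qquad\mathbf s(k)=\frac1{\pi\bar k}\int e^{i\bar k\bar z}q\psi .
\]
As $k\to\infty$, the bound on $g_k$ gives $e^{-ikz}\psi=1+O(1/|k|)$ locally uniformly, and so $\mathbf s=O(|k|^{-2})$. As $k\to0$, we have $G_k=G_0+b+O(|k|)$ locally uniformly, and \eqref{rankone} gives
\[
\psi=\frac{\psi_0}{1-\alpha b}+O(|k|b^2),\qquad\mathbf s=\frac\alpha{\pi\bar k(1-\alpha b)}+O(b^2).
\]
Thus $\mathbf s\in L^2(\C)$.

Since $q$ is supercritical, $\psi_0(z_0)=0$ for some $z_0$. The function $\nu(k)=e^{-ikz_0}\psi(z_0,k)/k$ is then $O(b^2)$ at the origin and asymptotic to $1/k$ at infinity, so it lies in $L^4$. For $k\neq0$ it satisfies
\[
\dbar_k\nu=\mathbf s(k)\,e^{-ikz_0-i\bar k\bar z_0}\,(\bar k/k)\,\bar\nu .
\]
The logarithmic bound makes the origin removable. Theorem \ref{thm:BU} gives $\nu=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sign}
Let $q\in C_c^\infty$ and $D(k;q)=0$. Then there is $p\in C_c^\infty$ such that $D(k;q+\eps p)<0$ for all small $\eps>0$.
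\end{lemma}

\begin{proof}
Let $h_1,\dots,h_n$ be a real basis of the kernel of $1-G_kq$, and $f_1,\dots,f_n$ a real basis of the kernel of its transpose. Put $h_m^*=G_{-k}f_m$. Then $f_m=qh_m^*$, so the $h_m^*$ are linearly independent solutions of $Lh=0$. Reducing the determinant to the kernel and cokernel gives
\[
D(k;q+\eps p)=C\eps^n\det\Big(\int p\,h_lh_m^*\Big)_{l,m}+O(\eps^{n+1}),
\]
where $C\ne0$ is real and independent of $p$.

By unique continuation, each of the two families is linearly independent on every open set. So $\det(h_l(z_j))$ and $\det(h_m^*(z_j))$ are both nonzero for an open dense set of $(z_1,\dots,z_n)$. Fix such points, and let $p\in C_c^\infty$ approximate the measure $\sum c_j\delta_{z_j}$. The determinant is then close to
\[
c_1\cdots c_n\det(h_l(z_j))\det(h_m^*(z_j)),
\]
and we can choose its sign through $c_1$.
\end{proof}

The next lemma follows the small-$k$ analysis of \cite[Section 3]{Nachman} and the argument of \cite[Theorem 3.1]{MP}. Exceptional curves near critical potentials were found in \cite{LV,MPS}; what we need is the sign of $D$. We use the fact that for a critical potential in $L^2_\rho$, the equation $L\psi=0$ has a solution bounded between two positive constants; see \cite[Theorem 5.6]{Murata} and \cite[Section 1]{CMMPSS}.

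\begin{lemma}\label{lem:near}
Let $q_*\in L^2_\rho$ be critical, with $\rho>1$. If $q$ is supercritical and sufficiently close to $q_*$ in $L^2_\rho$, then $D(k;q)<0$ for small $k$.
\end{lemma}

\begin{proof}
Fix $1<\rho'<\rho$. The map $z\mapsto\log(|z-\cdot|/\jb z)$ is continuous into $L^2_{-\rho'}$ and vanishes at infinity. Hence
\[
G_0f=\tfrac2\pi\Big(\int f\Big)\log\jb z+r_f,
\]
where $f\mapsto r_f$ is compact from $L^2_{\rho'}$ to $C_0(\C)$. So $G_0q$ is compact on the space of continuous functions that are $O(\log(2+|z|))$, and it depends continuously on $q\in L^2_\rho$.

Let $\psi_*$ be the bounded positive solution for $q_*$. The harmonic function $\psi_*-G_0q_*\psi_*$ grows at most logarithmically, so it is constant. It follows that $\int q_*\psi_*=0$, that the constant is $\lim_{z\to\infty}\psi_*>0$, and that we may normalize it to be $1$. If $h=G_0q_*h$, then
\[
\int q_*h=\int q_*h\,(\psi_*-G_0q_*\psi_*)=\int q_*\psi_*\,(h-G_0q_*h)=0 .
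\]
So $h\to0$ at infinity, and the maximum principle for $\nabla\cdot(\psi_*^2\nabla(h/\psi_*))=0$ gives $h=0$. Thus $1-G_0q$ is invertible for $q$ near $q_*$. For such $q$,
\[
\psi_0=\tfrac2\pi\alpha\log\jb z+(1+r_{q\psi_0}),
\]
and the last term is uniformly close to $\psi_*$. If $\alpha\ge0$ then $\psi_0>0$. Hence $\alpha<0$ when $q$ is supercritical.

Let $K_0=|q|^{1/2}G_0q^{1/2}$ and $K_0^b=|q|^{1/2}(G_0+b)q^{1/2}$. Then
\[
{\det}_2(1-K_0^b)=(1-\alpha b)\,e^{b\int q}\,{\det}_2(1-K_0),
\]
and $(1-K_0^b)^{-1}=O(|b|)$ as in \eqref{rankone}. For small $\eps>0$ we have $|g_k-G_0-b|\lesssim|kz|^\eps$. So the operator defining $D(k)$ differs from $K_0^b$ by $O(|k|^\eps)$ in Hilbert-Schmidt norm, and the determinant does not vanish on the segment between them. Therefore, for small $k$, $D(k)$ has the sign of $(1-\alpha b)\det_2(1-K_0)$.

At $q_*$ we have $\alpha=0$. We also have $D\ge0$, by Theorems \ref{thm:formula} and \ref{thm:global} and Proposition \ref{prop:limit}. So $\det_2(1-K_0)$ is positive at $q_*$, and hence nearby. If $\alpha<0$, then $1-\alpha b\to-\infty$ as $k\to0$.
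\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Let $\mathcal O$ be the set of data for which $P$ takes a negative value at some positive time and at some negative time. It is open in $H^s$ by Lemma \ref{lem:P}. Its elements blow up by Theorem \ref{thm:formula}, and they are supercritical by Theorem \ref{thm:global}.

(i) By continuity of $D$ we may assume $k^6\notin(-\infty,0]$. Then $q_0\in\mathcal O$ by Proposition \ref{prop:limit}.

(ii) The supercritical potentials form an open subset of $X$. Any nonempty open subset $W$ of it contains some $q\in C_c^\infty$. After multiplying $q$ by a number close to $1$, we may assume that $1-G_0q$ is invertible. By Lemmas \ref{lem:zero} and \ref{lem:sign}, $W$ contains a potential $q+\eps p$ with $D(k)<0$ for some $k$. This potential lies in $\mathcal O$, by the proof of (i).

(iii) Combine Lemma \ref{lem:near} with (i).
\end{proof}

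\section{Conclusion}\label{sec:open}

We have determined the lifespan of every solution with data in $H^s$, $s>-1$. Nonnegativity of $L$ is sufficient for global existence, and it is necessary outside a nowhere dense set of data. That set contains the lump. We have no description of the global solutions in it beyond the condition $P>0$, and its consequence $D\ge0$ for decaying data.

We do not treat the endpoint $s=-1$, where local well-posedness is open. In particular, Theorem \ref{thm:global} does not contain the result of \cite{NPT}, which holds at critical regularity and includes global dispersive bounds. It would also be of interest to extract the blow-up profile from \eqref{formula}, and to find an analogue of $\G$ at nonzero energy.

\appendix
\section{The Hilbert-Schmidt estimate}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:HS}]
Cover $\C$ by discs $B_\nu$ with centers $z_\nu$ and radii $1/\kappa_\nu$, where $\kappa_\nu=\kappa(z_\nu)$, so that any fixed dilates of the discs have bounded overlap. Choose $\chi_\nu,\tilde\chi_\nu\in C_c^\infty(3B_\nu)$ with $\sum\chi_\nu=1$ and $\tilde\chi_\nu\chi_\nu=\chi_\nu$, whose $n$th derivatives are $O(\kappa_\nu^n)$.

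Let $\mathcal H_\nu$ be $H^1(\C;V_\C)$ with the norm $\|f(z_\nu+\cdot/\kappa_\nu)\|_{H^1}$, the values being measured by $|\cdot|_{z_\nu}$. Put $\beta=1+s/2\in(1/2,1]$. Let $\mathcal H=\bigoplus\mathcal H_\nu$, with squared norm $\sum\kappa_\nu^{-2\beta-2}\|f_\nu\|^2$. We define $\widetilde K_Q$ on $\mathcal H$ by its blocks $\tilde\chi_\mu\G\chi_\nu Q$.

In the rescaled variables, each block is a product of two operators. The first is multiplication by $Q_\nu=\kappa_\nu^{-2}(\chi_\nu Q)(z_\nu+\cdot/\kappa_\nu)$, acting from $H^1$ to $H^{-1}$. Since $s>-1$, its squared Hilbert-Schmidt norm is a constant times
\[
\iint\frac{|\hat Q_\nu(\xi-\xi')|^2}{\jb\xi^2\jb{\xi'}^2}\lesssim\int|\hat Q_\nu(\xi)|^2\,\frac{\log(2+|\xi|)}{\jb\xi^2}\lesssim\|Q_\nu\|_{H^s}^2=\kappa_\nu^{-2-2s}\|\chi_\nu Q\|_{s,\kappa_\nu}^2 .
\]

The second has kernel $\tilde\chi_\mu\G\tilde\chi_\nu$. We claim that its norm from $H^{-1}$ to $H^1$ is $O(\Gamma_{\mu\nu})$, where
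\[
\Gamma_{\mu\nu}=\big(1+\sqrt{\kappa_\mu\kappa_\nu}\,|z_\mu-z_\nu|\big)^{-1}+(\kappa_\mu\kappa_\nu)^{-3/2}.
\]
If $5B_\mu$ and $5B_\nu$ are disjoint, then $\G$ is harmonic in each variable on $4B_\mu\times4B_\nu$, and it is $O(\Gamma_{\mu\nu})$ there by Corollary \ref{cor:bound}. So all its rescaled derivatives are $O(\Gamma_{\mu\nu})$ on $3B_\mu\times3B_\nu$. Otherwise $\kappa_\mu\asymp\kappa_\nu$ and $\Gamma_{\mu\nu}\asymp1$. In that case $\G-\frac2\pi\log(\kappa_\nu|z-w|)$ is harmonic in each variable and has bounded mean size on $4B_\mu\times4B_\nu$, so its rescaled derivatives are bounded. The logarithmic kernel itself gains two derivatives. This proves the claim.

There are about $\kappa^2$ discs per unit area. Hence
\[
\sum_\mu\Big(\frac{\kappa_\nu}{\kappa_\mu}\Big)^{2\beta+2}\Gamma_{\mu\nu}^2\lesssim\kappa_\nu^{2\beta+2}\int\kappa^{-2\beta}\Big(\frac1{(1+\sqrt{\kappa\kappa_\nu}\,|z-z_\nu|)^2}+\frac1{(\kappa\kappa_\nu)^3}\Big)dm(z).
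\]
The second term contributes $O(\kappa_\nu^{2\beta-1})$, because $\beta>1/2$. The first contributes $O(\log(1+\kappa_\nu))$ from the region $|z-z_\nu|\le\kappa_\nu^2/2$. It contributes $O(1)$ from the complement, where $|z-z_\nu|\gtrsim\kappa^2+\kappa_\nu^2$. Since $2\beta-3-2s=-4\sigma$, we obtain
\[
\|\widetilde K_Q\|_{\HS}^2\lesssim\sum_\nu\kappa_\nu^{-4\sigma}\|\chi_\nu Q\|_{s,\kappa_\nu}^2 .
\]

Next, $\sum\|\chi_\nu f\|_{s,\kappa_\nu}^2\lesssim\|f\|_{H^s}^2$ for $-1\le s\le0$. This is clear for $s=0$. For $s=-1$ it is dual to $\|\sum\chi_\nu g_\nu\|_{H^1}^2\lesssim\sum\|g_\nu\|_{1,\kappa_\nu}^2$, and the other cases follow by interpolation. The same holds for the cutoffs $\kappa_\nu^{-2\sigma}\jb z^\sigma\chi_\nu$, which satisfy the same bounds as $\chi_\nu$. Taking $f=\jb z^{-\sigma}Q$ gives the stated estimate.

Finally, let $Q\in C_c^\infty$. Then $\widetilde K_Q=XY$, where
\[
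Y(f_\nu)=Q\sum_\nu\chi_\nu f_\nu,\qquad Xg=(\tilde\chi_\mu\G g)_\mu .
\]
By the bounds above, these are bounded operators between $\mathcal H$ and $L^2(\operatorname{supp}Q;V_\C)$. The product $YX=Q\G$ has the same nonzero eigenvalues as $K_Q$.
\end{proof}

\end{document}
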